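# Varadhan's formula for Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$ we prove that the heat kernel of Liouville Brownian motion on the $\gamma$-Liouville quantum gravity sphere satisfies $t^{1/(d-1)}\log p_t(x,y)\to-\mathfrak c\,D(x,y)^{d/(d-1)}$ as $t\to0$, almost surely and uniformly in $x,y$. Here $D$ is the LQG metric, $d$ is its dimension and $\mathfrak c$ is a deterministic constant. The asymptotics remain valid down to distances $t^{1/d-\varepsilon}$.

## 1. Introduction

Fix $\gamma\in(0,2)$. Let $(\mathbb S,\mu,D)$ be the $\gamma$-Liouville quantum gravity (LQG) sphere [DMS], with its area measure and its metric [DDDF, GM]. Let $d=d_\gamma>2$ be the LQG dimension [DG1]. Liouville Brownian motion (LBM) is Brownian motion time-changed by $\mu$ [GRV, Be]. It has a jointly continuous symmetric transition density $p_t(x,y)$ with respect to $\mu$ [MRVZ, AK]. Put
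$$\Theta=\Theta_t(x,y)=\big(D(x,y)^d/t\big)^{1/(d-1)}.$$

To my knowledge, the best previous off-diagonal results are the following.

* For general $\gamma$, Ding, Zeitouni and Zhang [DZZ], combined with [DG1], identified the exponent for the free field in a planar domain: $-\log p_t(x,y)=t^{-1/(d-1)+o(1)}$ for fixed $x\ne y$. The uniform bounds of [MRVZ, AK] involve the Euclidean metric.
* For $\gamma=\sqrt{8/3}$, where $d=4$, Andres, Kajino, Kavvadias and Miller [AKKM] proved that, for some $\kappa>0$,
$$\exp\big(-\Theta\log^{\kappa}(D/t)\big)\le p_t(x,y)\le Ct^{-1}\log^\kappa(1/t)\exp\big(-c\,\Theta\log^{-\kappa}(e+D/t)\big).$$
Here $D=D(x,y)$, the constants are random, $t\le1/2$, and the lower bound requires $t<cD$. They note that they do not expect their method to give equally sharp bounds for other $\gamma$.

**Theorem 1.** *For every $\gamma\in(0,2)$ there is a deterministic $\mathfrak c\in(0,\infty)$ such that almost every $\gamma$-LQG sphere has the following property. For each $\varepsilon>0$ there is $t_0>0$ such that, for all $t<t_0$ and all $x,y\in\mathbb S$,*
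$$\exp\big(-(\mathfrak c+\varepsilon)\Theta-t^{-\varepsilon}\big)\le p_t(x,y)\le\exp\big(-(\mathfrak c-\varepsilon)\Theta+t^{-\varepsilon}\big).$$
*In particular, uniformly in $x,y$,*
$$\lim_{t\to0}t^{1/(d-1)}\log p_t(x,y)=-\mathfrak c\,D(x,y)^{d/(d-1)}.$$

Thus, for every $\delta>0$, we have $-\log p_t=(\mathfrak c+o(1))\Theta$ uniformly on $\{\Theta\ge t^{-\delta}\}$. Compared with [AKKM], the logarithmic factors multiplying $\Theta$ are removed, the upper and lower constants agree, and all $\gamma\in(0,2)$ are covered. The constant $\mathfrak c$ depends on the normalisation of $D$ and is not computed. In the near-diagonal regime $\Theta\le t^{-o(1)}$, the theorem does not supersede [AKKM].

**Method.** We study positive solutions of $\frac12\Delta u=L^d u\mu$ for large $L$. Section 3 introduces two local properties, which say that $\log u$ has slope at most, or at least, $aL$ with respect to $D$. They pass from one scale to the next with a summable loss in $a$. This gives two critical slopes $a^+$ and $a^-$, and Section 4 turns them into global estimates. Section 5 proves $a^+\le a^-$, and Section 6 concludes by a Tauberian argument.

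Comparing optimal Lipschitz constants, and steering geodesics through shortcuts by Cameron–Martin shifts, are ideas of Gwynne and Miller [GM]. Their uniqueness theorem does not apply here, because Weyl scaling of the limit is not known in advance. Bootstrapping Lipschitz constants across scales is used in [DG2, De].

## 2. Preliminaries

We write $B(z,r)$ for an open Euclidean disc, $B_r=B(0,r)$, and $cv$ for the concentric dilate of a disc $v$. The Euclidean $r$-neighbourhood of a set $P$ is $N_r(P)$. The $D$-length of a path is $\operatorname{len}(P)$, and $D(\cdot,\cdot;V)$ is the infimum of lengths of paths in $V$. All $\sigma$-fields are completed. The events below that quantify over paths and functions are analytic or coanalytic, hence measurable.

### 2.1 Facts about LQG

Let $Q=2/\gamma+\gamma/2>2$ and $\xi=\gamma/d<1$. Let $h$ be a whole-plane Gaussian free field, with circle averages $h_r(z)$ and $h_1(0)=0$. For $v=B(w,r)$ put
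$$h^v=h(w+r\,\cdot)-h_r(w),\qquad \phi(v)=h_r(w)+Q\log r .$$
Then $h^v$ has the law of $h$. We use the following known facts.

**(F1)** [DS, GM] The restriction of $h$ to an open set determines $\mu_h$ and path lengths there. Almost surely, for all continuous $f$, adding $f$ to $h$ multiplies the measure by $e^{\gamma f}$ and the length element by $e^{\xi f}$. For fixed $v$, the map $x\mapsto w+rx$ a.s. carries the measure and metric of $h^v+\phi(v)$ to those of $h$.

**(F2)** [DFGPS, Theorems 1.7, 1.8, Lemmas 3.8, 3.20], [MQ] Almost surely $D_h$ is geodesic and locally bi-Hölder with respect to the Euclidean metric, with deterministic exponents. Moreover $\sup_{|x-y|\le r}D_h(x,y;B(x,2r))\to0$ as $r\to0$, locally uniformly in $x$. For fixed $x,y$, the geodesic is a.s. unique and $\mathbb E D_h(x,y)<\infty$.

**(F3)** [DFGPS, Theorem 1.9] If $K_1,K_2$ are disjoint nontrivial continua in a domain $V$, then $D_h(K_1,K_2;V)$ has all positive and negative moments.

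**(F4)** The measure $\mu_h$ has full support, and $\mathbb E\sup_{x\in B_2,r\le2}r^{-\alpha}\mu_h(B(x,r))<\infty$ for some $\alpha>0$. The latter follows by summing the bound $\mathbb E\mu_h(B(x,r))^p\le Cr^{(2+\gamma^2/2)p-\gamma^2p^2/2}$ of [RV] over dyadic discs, since the exponent exceeds $2$ for $1<p<4/\gamma^2$.

**(F5)** Send the two marked points of the LQG sphere to $0$ and $\infty$. By construction, its field on $\mathbb C\setminus\{0\}$ is a copy of $h$ plus a continuous radial function. Its law is invariant under resampling the marked points from $\mu$ [DMS, Proposition A.13]. The coordinate change rules hold for all conformal maps simultaneously [SW], [De, Theorem 1.1]. Hence $\mathbb S$ is covered by two Möbius charts, in each of which the field is a copy of $h$ plus a continuous function.

### 2.2 Sub- and supersolutions

Let $\nu$ be a measure of full support with $\nu(B(x,r))\le Cr^\alpha$ locally. Let $W$ be Brownian motion, with laws $\mathbf P_x$ and exit times $\tau_V$. Let $F$ be its additive functional with Revuz measure $\nu$. Define two classes of positive continuous functions on an open set $V$ by distributional inequalities:
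$$\mathcal S^+(V,\nu)=\{u:0\le\tfrac12\Delta u\le u\nu\},\qquad \mathcal S^-(V,\nu)=\{u:\tfrac12\Delta u\ge u\nu\}.$$
Both classes are conformally invariant and consist of subharmonic functions. Functions in $\mathcal S^-$ have no local maxima. Increasing $\nu$ enlarges $\mathcal S^+$ and shrinks $\mathcal S^-$.

By the Feynman–Kac formula, for $x\in V'\Subset V$,
$$\pm\Big(u(x)-\mathbf E_x\big[e^{-F(\tau_{V'})}u(W_{\tau_{V'}})\big]\Big)\ge0\qquad\text{if }u\in\mathcal S^\pm(V,\nu).\tag{1}$$
For a disc $B$, the function $x\mapsto\mathbf E_xe^{-F(\tau_B)}$ is positive and continuous on $\bar B$, is less than $1$ in $B$, and lies in both classes. With $G_B$ the Green function, put
$$\mathcal K_\nu(B)=\sup_x\mathbf E_xF(\tau_B)=\sup_x\int G_B(x,y)\,\nu(dy).$$
Locally, $\mathcal K_\nu(B(z,r))\le Cr^\alpha$.

**Lemma 2.** *If $u\in\mathcal S^+(B(z,2r),\nu)$, then the oscillation of $\log u$ on $\bar B(z,r)$ is at most $C(1+\mathcal K_\nu(B(z,2r)))$, where $C$ is universal.*

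*Proof.* Let $m=\max_{\bar B(z,r)}u$ and $x\in\bar B(z,r)$. Let $E$ be the event that $W$ makes a loop around $\bar B(z,r)$ before $\tau=\tau_{B(z,3r/2)}$. Then $\mathbf P_x(E)\ge c$. On $E$, the maximum principle forces $W$ to hit $\{u\ge m\}$ before $\tau$. By (1) and Jensen's inequality,
$$u(x)\ge m\,\mathbf E_x[e^{-F(\tau)};E]\ge mc\exp\big(-\mathcal K_\nu(B(z,2r))/c\big).\qquad\square$$

### 2.3 Two estimates for the field

**Lemma 3.** *Let $(V,V')$ be $(B_{3/2},B_2)$ or $(B_7\setminus\bar B_{1/2},\,B_8\setminus\bar B_{1/4})$. There is a constant $p_*$ with the following property. Let $(V_i,V_i')$ be finitely many scaled translates of $(V,V')$, with the $V_i'$ disjoint. If $E_i$ is determined by $h|_{V_i}$ modulo constants, then $\mathbb P(\bigcap E_i)\le\prod\mathbb P(E_i)^{1/p_*}$.*

*Proof.* Let $f_i\in C_c^\infty(V_i)$ have mean zero. Let $\chi_i\in C_c^\infty(V_i')$ be rescalings of a fixed cutoff equal to $1$ on $V$. For smooth $g$, let $\bar g_i$ be its mean on $V_i'$. Poincaré's inequality gives
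$$\int gf_i=\int\chi_i(g-\bar g_i)f_i\le C\operatorname{Var}(h,f_i)^{1/2}\,\|\nabla g\|_{L^2(V_i')}.$$
Sum over $i$, apply Cauchy–Schwarz, and take the supremum over $g$ of unit Dirichlet norm. This gives $\operatorname{Var}\sum_i(h,f_i)\le p_*\sum_i\operatorname{Var}(h,f_i)$ for a constant $p_*$.

By [CDP, Theorem 1], if the covariance of a centred Gaussian vector with blocks $X_i$ is at most $p_*$ times its block-diagonal part, then $\mathbb E\prod\varphi_i(X_i)\le\prod\|\varphi_i(X_i)\|_{p_*}$ for all $\varphi_i\ge0$. It remains to approximate each $E_i$ by events depending on finitely many test functions. $\square$

A *grid disc of generation $k$* is a disc $B(w,2^{-k})$ with $w\in2^{-k-2}\mathbb Z^2\cap B_4$. Put
$$\phi_k(z)=\phi(B(z,2^{-k})),\qquad A_k(z)=\{w:2^{-k-1}<|w-z|<2^{-k}\}.$$
Let $b_0=(Q-2)/2$ and $\Lambda=\max(32/b_0,\,2\gamma/\alpha)$. Given $T>0$, put
$$N=\lceil\Lambda T\rceil,\qquad\bar\phi_k(z)=\max\Big(-T,\ \sup_{j\ge k}\phi_j(z)\Big).$$

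**Lemma 4.** *There is $C_0=C_0(\gamma)$ such that, for each $\beta>0$ and all large $T$, with probability at least $1-Ce^{-2T}$ the following hold for all $z\in\bar B_{1/2}$.*

* **(R1)** $|\phi_0(z)|\le\beta T$, *and* $\phi_k(z)\le-T$ *for* $k\ge N/2$.
* **(R2)** $|\phi_j(w)-\phi_k(z)|\le\beta T+C_0\sqrt{T(j-k)}$ *for* $0\le k\le j\le2N$ *and* $|w-z|\le2^{1-k}$.
* **(R3)** *For $k\le N$, every path crossing $A_k(z)$ has length at least $e^{\xi(\phi_k(z)-\beta T)}$.*
* **(R4)** *For every $k\ge0$, some Jordan loop $\ell\subset A_k(z)$ surrounding $z$ has $\operatorname{len}(\ell)+D_h(z,\ell)\le e^{\xi(\bar\phi_k(z)+\beta T)}$.*

*Proof.* By Gaussian concentration, and by (F3) applied to the rectangles of a fixed fine grid, there is a variable $Y(h)\ge0$ with all exponential moments such that:

* $|h_1(w)|\le Y$ for $|w|\le4$;
* for each $z\in\bar B_1$, every crossing of $A_0(z)$ has length at least $e^{-\xi Y}$;
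* for each $z\in\bar B_1$, some Jordan loop in $A_0(z)$ surrounding $z$, and some path from $\partial B(z,1/4)$ to $\partial B(z,1)$, have lengths at most $e^{\xi Y}$.

A grid disc $v$ of generation $k$ has $\mathbb Ee^{2\phi(v)}\le C4^{k(1-Q)}$, and there are $O(4^k)$ such discs. Fix a small $\beta'>0$. By Markov's inequality, with probability at least $1-Ce^{-2T}$, all grid discs satisfy
$$Y(h^v)\le\beta'(T+k),\qquad\phi(v)\le T-b_0k.$$
For $k\ge N/2$ these imply $\phi(v)+2Y(h^v)\le-2T-b_0k/4$. Using the nearest grid disc to $z$ gives (R1) and (R3).

The loops and paths around $z$ of generations $j\ge k$ form a connected set accumulating at $z$. Summing their lengths gives (R4).

Finally, $h_{2^{-j}}(w)-h_{2^{-k}}(w)$ is centred Gaussian with variance $(j-k)\log2$. A union bound shows that its absolute value is at most $C\sqrt{T(j-k)}$ for all $w\in2^{-2N}\mathbb Z^2\cap B_4$ and $k\le j\le2N$, except with probability $e^{-2T}$. The bounds on $Y$ control changes of centre, and $j-k\le C\sqrt{T(j-k)}$. This gives (R2). $\square$

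## 3. Renormalisation

Consider a measure $\nu$, a metric $D$ and a disc $B=B(z,r)$. An *exit path* is a path $P:[0,1]\to\bar B$ from $z$ that first meets $\partial B$ at time $1$. For $a>0$ we define three properties *at $(z,r)$*. Throughout the paper, $g$ denotes $\log u$.

* $\mathrm A^+(a)$: for every $u\in\mathcal S^+(B,\nu)$ and every exit path $P$, there is $t<1$ with $g(z)-g(P(t))<a\operatorname{len}(P|_{[0,t]})$.
* $\mathrm A^-(a)$: for every $u\in\mathcal S^-(B,\nu)$ and every exit path $P$, there is $w\in B$ with $g(w)-g(z)>aD(P\cap B,w;B)$.
* $\mathrm A^*(a)$: for every $u\in\mathcal S^-(B,\nu)$, there is $w\in B$ with $g(w)-g(z)>aD(z,w;B)$.

Clearly $\mathrm A^*(a)$ implies $\mathrm A^-(a)$. Each property persists when the neighbourhood $B$ of $z$ is enlarged. We say that a field has a property if its measure and metric do. By (F1) we have the following monotonicity.

**(M)** Lowering the field by a continuous function with values in $[0,\epsilon]$ turns $\mathrm A^+(a)$ into $\mathrm A^+(ae^\epsilon)$. Raising it by such a function turns $\mathrm A^-(a)$ into $\mathrm A^-(ae^{-\epsilon})$, and likewise for $\mathrm A^*$.

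Let $q^\pm(a,s)$ be the probability that $h+s$ fails $\mathrm A^\pm(a)$ at $(z,1/4)$ for some $z\in\bar B_{1/2}$. This event depends only on $h|_{B_{3/4}}$. The Cameron–Martin formula and Cauchy–Schwarz therefore give
$$q^\pm(a,s')\le e^{C(s-s')^2}q^\pm(a,s)^{1/2}.\tag{2}$$

**Lemma 5.** *Fix $\zeta\in(0,1/4]$, $c>0$ and a sign $\pm$. There is $T_0$ such that the following holds for all $T\ge T_0$, $a>0$ and $s\in\mathbb R$. Suppose that*
$$q^\pm(a,s')\le e^{-cT}\quad\text{for all }s'\in I:=s-T+[\zeta T/2,\,3\zeta T].$$
*Then, with probability at least $1-e^{-T}$, for all $z\in\bar B_{1/2}$ and $k\ge0$ with $\bar\phi_k(z)\ge-(1-2\zeta)T$, the field $h+s$ has at $(z,2^{-k})$ the property $\mathrm A^+(ae^{2/T})$ in case $+$, and the property $\mathrm A^*(ae^{-2/T})$ in case $-$.*

*Proof.* **Step 1: there are few bad scales.** Call a grid disc $v$ *bad* if, for some $s'\in I\cap T^{-1}\mathbb Z$, the field $h^v+s'$ fails $\mathrm A^\pm(a)$ at $(x,1/4)$ for some $x\in\bar B_{1/2}$. This has probability at most $T^2e^{-cT}$. Call a scale $j\le N$ *bad for $z$* if a bad grid disc of generation $j+5$ meets $\overline{A_j(z)}$.

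If $z$ has $2m$ bad scales, then $m$ of them have the same parity, and the corresponding discs have disjoint doubles. There are at most $C4^N(CN)^m$ such configurations as $z$ varies. Indeed, once the scales and the smallest disc are chosen, each other disc has boundedly many positions. By Lemma 3 we can fix $m=m(c,\gamma)$ so that, except with probability $e^{-2T}$, every $z$ has fewer than $2m$ bad scales.

**Step 2: a good annulus with a short inner loop.** Fix an integer $J>8m$ with $C_0\sqrt{2\Lambda/J}<\zeta/8$. Put $\theta=\zeta/J$ and $\beta=\theta/10$, and work also on the event of Lemma 4.

Take $z,k$ as in the statement. For $0\le i\le J$ let $l_i=-T+2\zeta T-i\theta T$, and let $k_i$ be the last index with $\phi_{k_i}(z)\ge l_i$. By (R1) and (R2),
$$k\le k_0,\qquad k_i+2\le k_{i+1},\qquad k_J<N/2,\qquad l_i\le\phi_{k_i}(z)=\bar\phi_{k_i}(z)\le l_i+2\beta T.$$
At least $J/2$ of the intervals $[k_i,k_{i+1}]$ have length at most $N/J$. Fewer than $4m$ of them contain a bad scale. Choose a short interval $[k',k'']=[k_i,k_{i+1}]$ with no bad scale, and put $R=2^{-k'}$.

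Let $v$ be a grid disc of generation $j+5$ meeting $\overline{A_j(z)}$, where $k'\le j\le k''$. By (R2), $|\phi(v)-l_i|\le\zeta T/4$. So the two points of $T^{-1}\mathbb Z$ adjacent to $s+\phi(v)$ lie in $I$. Put $a_1=ae^{\pm1/T}$. By (F1) and (M),
$$h+s\text{ has }\mathrm A^\pm(a_1)\text{ at }(x,|x-z|/32)\quad\text{whenever }2^{-k''-1}\le|x-z|\le R.\tag{3}$$

From now on, the measure and lengths are those of $h+s$. By (R2) and (R3), every path from $\partial B(z,R/4)$ to $\partial B(z,R/2)$ has length at least $\sigma:=e^{\xi(s+l_i-3\beta T)}$. By (R4), there is a Jordan loop $\ell\subset A_{k''}(z)\subset B(z,R/4)$ surrounding $z$ with
$$\operatorname{len}(\ell)+D(z,\ell)\le\sigma e^{-\xi(\theta-6\beta)T}\le\sigma/T^2.\tag{4}$$
It suffices to prove the required property in $B=B(z,R)$.

**Step 3: case $+$.** Let $u\in\mathcal S^+(B)$ and let $P$ be an exit path. Stop $P$ when it first reaches $\partial B(z,3R/4)$. We may assume that the stopped path has finite length.

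Choose $x'\in\ell$ with $g(x')\ge g(z)$, by the maximum principle. Let $P'$ run along $\ell$ from $x'$ to the last point of $P$ on $\ell$, and then follow $P$. Let $x=P'(t^*)$, where $t^*$ maximises
$$g(P'(t))+a_1\operatorname{len}(P'|_{[0,t]}).$$
By (3) and maximality, the rest of $P'$ cannot leave $B(x,|x-z|/32)$. Hence $|x-z|>R/2$. So $x=P(t)$ for a time $t$ with $\operatorname{len}(P|_{[0,t]})\ge\sigma$. Comparing $t^*$ with $0$ and using (4),
$$g(z)-g(P(t))\le a_1\big(\operatorname{len}(\ell)+\operatorname{len}(P|_{[0,t]})\big)<ae^{2/T}\operatorname{len}(P|_{[0,t]}).$$

**Step 4: case $-$.** Let $u\in\mathcal S^-(B)$. Let $\Omega$ be the inside of $\ell$, and put $f=D(\bar\Omega,\cdot\,;B)$. Let $x$ maximise $g-a_1f$ on $\bar B(z,3R/4)$. Since $g$ has no local maximum, $x\notin\Omega$.

Suppose that $|x-z|\le R/2$, and put $B'=B(x,|x-z|/32)$. There is an exit path $P$ of $B'$ on which $f\le f(x)$. To construct it, take nearly minimising paths from $x$ to $\bar\Omega$, stop them on $\bar\Omega\cup\partial B'$, and pass to an Arzelà–Ascoli limit. If the limit ends in $\bar\Omega$, continue inside $\bar\Omega$ to $z\notin B'$. Then stop at the first visit to $\partial B'$.

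By (3), some $w\in B'$ satisfies
$$g(w)-g(x)>a_1D(P\cap B',w;B')\ge a_1(f(w)-f(x)).$$
This contradicts maximality. Hence $|x-z|>R/2$, and so $f(x)\ge\sigma$. By (4), $D(z,x;B)\le(1+T^{-2})f(x)$. Therefore
$$g(x)-g(z)\ge a_1f(x)>ae^{-2/T}D(z,x;B).\qquad\square$$

Define the critical slopes
$$a^+=\inf\{a>0:\inf_sq^+(a,s)=0\},\qquad a^-=\sup\{a>0:\inf_sq^-(a,s)=0\}.$$

**Proposition 6.** *We have $a^+<\infty$ and $a^->0$. As $s\to\infty$, $q^+(a,s)=O(e^{-s})$ for $a>a^+$, and $q^-(a,s)=O(e^{-s})$ for $0<a<a^-$.*

*Proof.* Lemma 2 and the bound $\inf_zD(z,\partial B(z,1/8))>0$ show that $q^+(a,0)\to0$ as $a\to\infty$. Here and below $z$ ranges over $\bar B_{1/2}$. By a finite covering, $\sup_z\mathbf E_ze^{-F(\tau_{B(z,1/8)})}<1$ a.s. Also $D(z,w;B(z,1/4))$ is a.s. bounded for $|w-z|\le1/8$. So (1) shows that $q^-(a,0)\to0$ as $a\to0$. This proves the first assertion.

Now suppose that $\inf_sq^\pm(a,s)=0$, and fix a large $T_1$. By (2) there is $s_0$ with $q^\pm(a,s_0+T)\le e^{-T}$ for all $T\in[T_1/8,T_1]$. Put
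$$a_T=a\exp\big(\pm(48/T_1-6/T)\big).$$
We claim that $q^\pm(a_T,s_0+T)\le e^{-T}$ for all $T\ge T_1/8$. We use induction over the intervals $[T_1/8,(4/3)^nT_1]$, the case $n=0$ being clear.

If the claim holds for all $T'\in[T/8,3T/4]$, then $q^\pm(a_Te^{\mp2/T},s_0+T')\le e^{-T/8}$ for these $T'$, since $6/T'\ge8/T$. Apply Lemma 5 with $\zeta=1/4$, $c=1/8$, $s=s_0+T$ and $k=2$. On the event constructed in its proof, $\phi_2(z)\ge-T/2$ for all $z$, by (R1) and (R2). This proves the claim for $T$. Since $T_1$ can be arbitrarily large, the proposition follows. $\square$

## 4. Global estimates

In this section $(\mu,D)$ is either the LQG sphere, or $(\mu_{h+f},D_{h+f})$ on $\mathbb C$ with $f$ continuous. The statements hold almost surely, simultaneously for all $f$. On the sphere, discs and $|x-y|$ refer to the round metric. We fix a compact set $K$ and numbers $a>a^+$, $0<a'<a^-$ and $\zeta>0$.

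The classes $\mathcal S^\pm$ and the properties $\mathrm A$ now refer to the pair $(L^d\mu,LD)$. For $L=e^{\xi s}$, this corresponds to adding $s$ to the field. Call a Jordan domain $\Omega$ *adapted to $(z,r)$* if $B(z,r/8)\subset\Omega\Subset B(z,r)$.

**Lemma 7.** *There is $r_1>0$ such that, for all large $L$, all $z\in K$ and all $r\le r_1$, both of the following hold.*

$(+)$ *Either $\mathrm A^+(a)$ holds at $(z,r)$, or some adapted $\Omega$ satisfies $g(z)\le\min_{\partial\Omega}g+L^\zeta$ for all $u\in\mathcal S^+(B(z,r))$.*

$(-)$ *Either $\mathrm A^*(a')$ holds at $(z,r)$, or some adapted $\Omega$ satisfies $LD(z,w;\bar\Omega)\le L^\zeta$ for all $w\in\partial\Omega$.*

*Proof.* Since $\zeta$ is arbitrary, we may take it small and allow errors $L^{C\zeta}$ with $C=C(\gamma)$. First consider the field $h$, the set $K=\bar B_{1/2}$, and $L=e^{\xi s}$ with $s\in\{\sqrt n:n\in\mathbb N\}$.

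Put $T=s$. By Proposition 6, Lemma 5 applies with $c=\zeta/4$ and any fixed slope in $(a^+,a)$, respectively $(a',a^-)$. By Borel–Cantelli, its conclusions hold for all large such $s$, as do those of Lemma 4 with $\beta=\zeta/2$.

Choose $k$ with $r/2<2^{-k}\le r$. If $\bar\phi_k(z)\ge-(1-2\zeta)s$, the first alternatives hold. So assume that $\bar\phi_k(z)<-(1-2\zeta)s$. Then (R4) gives $(-)$.

For $(+)$, suppose first that $k>N$. Then $\mathcal K_{L^d\mu}(B(z,2^{-k}))\le1$ by the choice of $\Lambda$, and Lemma 2 applies with $\Omega=B(z,2^{-k-1})$.

For $k\le N$, call a grid disc $v$ *heavy* if $\mathcal K_{\mu_{h^v}}(B_1)>e^{\zeta s}$. By (F4) this has probability at most $Ce^{-\zeta s}$. Fix a large $m=m(\zeta,\gamma)$, and then $j$ with $2^j>80m$. There are at most $C_{j,m}4^N$ configurations of $m$ grid discs of generation $k+j$ inside a disc $B(z,2^{-k})$ with $k\le N$. By Lemma 3 and Borel–Cantelli, eventually none of them consists of heavy discs with disjoint doubles.

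So the heavy discs of generation $k+j$ in $B(z,2^{-k})$ are covered by $m$ discs of radius $5\cdot2^{-k-j}$. Some circle about $z$, of radius in $[\frac58,\frac34]2^{-k}$, avoids them. Cover this circle by a bounded number of discs $\frac12v$ meeting it, where each $v$ is a grid disc of generation $k+j$. These $v$ are not heavy, so (R2) gives
$$\mathcal K_{L^d\mu}(v)\le e^{\gamma(s+\phi(v))+\zeta s}\le e^{(3\gamma+1)\zeta s}.$$
By Lemma 2, $g$ oscillates by at most $L^{C\zeta}$ on the circle. Its maximum there is at least $g(z)$. This proves $(+)$.

Now add a continuous $f$ and allow all large real $s$. On a sufficiently small disc, $s+f$ lies between two numbers of the form $\sqrt n$ whose difference is as small as we like. Apply $(+)$ at the larger and $(-)$ at the smaller, with slightly better slopes, and use (M). Translation invariance of $h$ modulo constants extends the result to every compact $K$.

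The statement is local, and conformal maps are almost similarities on small discs. The domains constructed above contain $B(z,r/4)$. So (F5) gives the result on the sphere. $\square$

By (F2) and (F4), we can fix $M=M(\gamma)$ such that, for large $L$, all discs of radius at most $8L^{-M}$ near $K$ have $\mathcal K_{L^d\mu}\le1$ and $LD$-diameter at most $1$.

**Proposition 8.** *Fix $r_0>0$. For all large $L$, all $\rho\in[\exp(-L^{\zeta/4}),L^{-M}]$ and all closed discs $O=\bar B(o,\rho)$, the following hold.*

(a) *Let $P\subset K\setminus B(o,2\rho)$ be a path from $x$ to $y$, and let $u\in\mathcal S^+(N_{r_0}(P)\setminus O)$. Then*
$$g(x)-g(y)\le aL\operatorname{len}(P)+L^\zeta.$$

(b) *Let $V\subset K$ be open. Let $u$ be positive and continuous on $\bar V$, with $u\in\mathcal S^-(V\setminus O)$. For each $x\in V$ there is $w\in\bar V$, with $|w-o|\le2\rho$ or $\operatorname{dist}(w,\partial V)\le r_0$, such that*
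$$g(w)-g(x)\ge a'LD(x,w)-L^\zeta.$$

In the plane we may take $o$ far away, so that $O$ plays no role.

*Proof.* We may assume $r_0\le r_1$. Both parts use the following count. Suppose that points $z_j\in K$ have radii
$$\rho_j=\min(r_0,\,|z_j-o|/2,\,|z_j-y|)\ge\rho/2,$$
and that $|z_i-z_j|\ge\rho_j/8$ for $i>j$. By packing, boundedly many $\rho_j$ lie in each dyadic interval. So there are at most $C\log(1/\rho)\le CL^{\zeta/4}$ points. In (b) we omit the term $|z_j-y|$. We apply Lemma 7 with $\zeta/2$.

(a) We may assume that $P$ has finite length and is parametrised by length. Put $t_0=0$. Given $t_j$, let $t_j^*$ maximise $g(P(t))+aLt$ over $t\ge t_j$, and put $z_j=P(t_j^*)$.

If $|z_j-y|\le\rho/2$, stop. In that case $g(z_j)\le g(y)+C$ by Lemma 2.

Otherwise the rest of $P$ leaves $B(z_j,\rho_j)$, so $\mathrm A^+(a)$ fails at $(z_j,\rho_j)$ by maximality. Take $\Omega$ from $(+)$, and let $t_{j+1}$ be the last time at which $P$ is in $\bar\Omega$. Then $g(z_j)\le g(P(t_{j+1}))+L^{\zeta/2}$, and all later $z_i$ lie outside $\Omega$. The count applies, and summing the inequalities proves (a).

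(b) Put $x_0=x$. Given $x_j$, let $z_j$ maximise $g-a'LD(x_j,\cdot)$ on $\bar V$. Thus $g(z_j)-g(x_j)\ge a'LD(x_j,z_j)$.

If $|z_j-o|\le2\rho$ or $\operatorname{dist}(z_j,\partial V)\le r_0$, stop and put $w=z_j$.

Otherwise $\mathrm A^*(a')$ fails at $(z_j,\rho_j)$, by maximality and the triangle inequality. Take $\Omega$ from $(-)$, and let $x_{j+1}$ maximise $g$ on $\partial\Omega$. Then $LD(z_j,x_{j+1})\le L^{\zeta/2}$, and $g<g(x_{j+1})$ on $\Omega$. Since $g$ is nondecreasing along the sequence, all later $z_i$ lie outside $\Omega$. The count and the triangle inequality prove (b). $\square$

## 5. Comparison of the critical slopes

**Proposition 9.** $a^+\le a^-$.

Suppose not, and fix $a^-<a_0<a_1<a_2<a^+$. We shall show that a positive fraction of a geodesic consists of pieces on which the slope is at most $a_2$. This will contradict the definition of $a^+$.

In this section $D=D_h$. Put
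$$H_s(x,y;V)=e^{-\xi s}\sup\{g(x)-g(y):u\in\mathcal S^+(V,\mu_{h+s})\}.$$
This is nonnegative and satisfies the triangle inequality. It decreases when $V$ is enlarged or the field is lowered. By Proposition 8(a), for fixed $r>0$ and paths $P$ from $x$ to $y$,
$$H_s(x,y;N_r(P))\le a^+\operatorname{len}(P)+o(1)\qquad(s\to\infty).\tag{5}$$
This holds a.s., uniformly over paths of bounded length in a compact set. It also holds with $h+f$ in place of $h$, for every continuous $f$.

### 5.1 Patterns

A *pattern at level $s$* consists of points $z\in\bar B_{1/2}$ and $w\in\bar B(z,1/16)$, a path $P_1$ from $w$ and a path $P_2$ from $z$. Both paths end at their first visit to $\partial B(z,1/5)$, and we require
$$D(P_1,P_2;B(z,1/4))\ge\eta,\qquad H_s(w,z;B(z,1/8))\le a_1\eta.$$
The constant $\eta$ is fixed by the next lemma. The existence of a pattern depends only on $h|_{B_{3/4}}$.

**Lemma 10.** *There are $\eta,p>0$ and $s_1$ such that, for every $s\ge s_1$, a pattern at level $s$ exists with probability at least $p$.*

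*Proof.* Since $a_0>a^-$, there is $p>0$ with $q^-(a_0,s)\ge2p$ for all $s$. Put $L=e^{\xi s}$, and let $F$ correspond to $\mu_{h+s}$. Proposition 8(b), applied to $x\mapsto\mathbf E_xe^{-F(\tau_{B(z,1/16)})}$, gives for large $s$ and all $z\in\bar B_{1/2}$
$$\mathbf E_ze^{-F(\tau_{B(z,1/16)})}\le\exp\big(-\tfrac12a^-LD(z,\partial B(z,1/32))+L^{1/2}\big).$$
Take $\eta$ small and $s_1$ large. Then, with probability at least $1-p$, the left side is at most $e^{-2a_0\eta L}$ for all $z$, and the bounds defining $M$ hold near $\bar B_1$.

Suppose in addition that $h+s$ fails $\mathrm A^-(a_0)$ in some $B=B(z,1/4)$. Then there are an exit path $P$ and $u\in\mathcal S^-(B,\mu_{h+s})$ with
$$g(z)=0,\qquad g\le a_0LD(P\cap B,\cdot\,;B).\tag{6}$$
Put $l=a_0\eta L+1$, and let $\tau$ be the exit time of $B(z,1/16)\cap\{g<l\}$. By (1), $\mathbf E_ze^{-F(\tau)}\ge e^{-l}$. Exits through $\partial B(z,1/16)$ contribute at most $e^{-2a_0\eta L}$, so
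$$\mathbf E_z[e^{-F(\tau)};g(W_\tau)=l]\ge\tfrac12e^{-l}.$$
Cover $\{g=l\}\cap\bar B(z,1/16)$ by $CL^{2M}$ discs of radius $L^{-M}$ centred on it. For one of the centres $w$,
$$\mathbf E_z[e^{-F(\tau)};|W_\tau-w|\le L^{-M}]\ge cL^{-2M}e^{-l}.$$
By (1) and Lemma 2, every $\tilde u\in\mathcal S^+(B(z,1/8),\mu_{h+s})$ satisfies $\tilde u(z)\ge cL^{-2M}e^{-l}\tilde u(w)$. Hence $H_s(w,z;B(z,1/8))\le a_1\eta$ if $s_1$ is large.

By the maximum principle, $\{g>a_0\eta L\}$ contains a path $P_1$ from $w$ to $\partial B(z,1/5)$. Let $P_2$ be $P$ stopped on that circle. By (6), $D(P_1,P_2;B)\ge\eta$. $\square$

### 5.2 Steering a geodesic through a pattern

Let $\omega_-,\omega_+$ be positive nondecreasing functions on $(0,1]$, with $\omega_+(0+)=0$. Call $h$ *tame* if, for all $r\le1$:

* every path in $B_5$ of Euclidean diameter at least $r$ has length at least $\omega_-(r)$;
* $D(x,y;B_5)<\omega_+(r)$ for all $x,y\in B_4$ with $|x-y|\le r$.

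By (F2), suitable deterministic $\omega_\pm$ make the probability of tameness as close to $1$ as we wish.

Tameness has the following consequence. If $E\subset\bar B_3$ is connected and $r\le 1$, any two points of $E$ are joined in $N_r(E)$ by a path of length at most $C(r,\omega_\pm)$. Indeed, take $r'$ with $\omega_+(r')<\omega_-(r)$, and use a chain of $O(r'^{-2})$ points of $E$ with steps at most $r'$.

A *shortcut at level $s$ in a disc $v$* is a subpath of a geodesic, contained in $5v$ and running from some $y_1$ to some $y_2$, such that
$$H_s(y_1,y_2;6v)\le a_2D(y_1,y_2).$$

**Lemma 11.** *Given $\omega_\pm$ and $\kappa>0$, there are constants $\lambda,\sigma>0$, a finite set $\mathcal F\subset C_c^\infty(B_4)$ and an a.s. finite $s_2(h)$ with the following property. Let $x,y\notin B_8$ and $s\ge s_2(h)$. Suppose that $h$ is tame, that it has a pattern at level $s-\lambda$, and that*
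$$D(x,y;\mathbb C\setminus\bar B_1)\ge D(x,\bar B_3)+D(y,\bar B_3)+\kappa.\tag{7}$$
*Then there is $f\in\mathcal F$ such that, for the field $h+f$, every geodesic from $x$ to $y$ has a shortcut at level $s$ in $B_1$ of length at least $\sigma$.*

*Proof.* All constants chosen below are deterministic.

**Construction.** Let $\Delta_1=D(x,\bar B_3)$ and $\Delta_2=D(y,\bar B_3)$, attained at $x_1,x_2\in\partial B_3$. Choose $r_1<1/10$ with $\omega_+(3r_1)<\min(\kappa/2,\omega_-(1))$. Then any point within $3r_1$ of $x_i$ is joined to $x_i$ by a path of length less than $\kappa/2$ avoiding $\bar B_1$. By (7), $|x_1-x_2|>3r_1$.

Let $(z,w,P_1,P_2)$ be the pattern. Tameness bounds the Euclidean distance between $P_1$ and $P_2$ from below. Extend each $P_i$ through the annular region $\bar B_3\setminus B(z,1/5)$ to a path $\hat P_i$ that ends at $x_i$ and is radial outside $B_2$. Interpolating angles across this region, we can keep $\operatorname{dist}(\hat P_1,\hat P_2)\ge r_2$ for a constant $r_2\in(0,1)$.

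Tameness also gives $D(w,z;B(z,1/8))\le C_1$. Choose $\lambda$ large, and then $\delta<\min(r_1,r_2/4,1/100)$ small, so that the numbers
$$\epsilon=C_1e^{-\xi\lambda}+8\omega_+(\delta),\qquad\sigma=e^{-\xi\lambda}(\eta-2\omega_+(\delta))$$
satisfy
$$\max(\epsilon,\sigma)<\min\big(\kappa/2,\,\omega_-(r_1),\,\omega_-(r_2/2),\,\omega_-(1/100)\big),\qquad a_1\eta e^{-\xi\lambda}+6a^+\omega_+(\delta)<a_2\sigma.\tag{8}$$

Let $U_i=\overline{N_\delta(\hat P_i)}$. Choose smooth functions $\chi_0,\chi_1,\chi_2$ with values in $[0,1]$ as follows. The function $\chi_0$ equals $1$ on $B(z,1/8)$ and is supported in $B(z,1/6)$. For $i=1,2$, the function $\chi_i$ equals $1$ on $N_{\delta/2}(\hat P_i)$ and is supported in $U_i$. By rounding to a fine grid, all three can be taken from a fixed finite list. Put
$$f=-\lambda\chi_0-\lambda'(\chi_1+\chi_2),\qquad D'=D_{h+f}.$$
By the consequence of tameness noted above, we can fix $\lambda'$ so large that
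$$D'(y_1,y_2;B_4)\le3\omega_+(\delta)\quad\text{whenever }y_1,y_2\text{ lie in the same }U_i.\tag{9}$$
The possible functions $f$ form the finite set $\mathcal F$. Passing through $w$ and $z$, we obtain
$$D'(x,y)\le\Delta_1+\Delta_2+\epsilon-2\omega_+(\delta).\tag{10}$$

**The geodesic visits $U_1$ and then $U_2$.** Let $\Gamma$ be a $D'$-geodesic from $x$ to $y$. By (7) and (10), it meets $U_1\cup U_2\cup\bar B_1$, which contains the support of $f$. Let $y_1,y_2$ be its first and last points in this set.

The parts of $\Gamma$ before $y_1$ and after $y_2$ have the same length for $D$ and $D'$. These lengths are at least $\Delta_1-\omega_+(\delta)$ and $\Delta_2-\omega_+(\delta)$. By (10), they are at most $\Delta_1+\epsilon$ and $\Delta_2+\epsilon$, and the middle part has $D'$-length at most $\epsilon$. In particular, the middle part stays in $B_5$.

Since $\epsilon<\omega_-(r_1)$, we have $y_1\notin B_{3-r_1}$. So $y_1\in U_i$ and $|y_1-x_i|\le3r_1$ for some $i$. If $i=2$, the route $x\to y_1\to x_2\to y$ avoids $\bar B_1$ and has $D$-length less than $\Delta_1+\Delta_2+\epsilon+\kappa/2$. This contradicts (7). Thus $y_1\in U_1$, and likewise $y_2\in U_2$.

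**The middle part has length at least $\sigma$.** It contains a path from $U_1$ to $U_2$ whose interior avoids both sets. On this path $f=-\lambda\chi_0$. There are three cases.

* If it avoids $B(z,1/6)$, its $D'$-length is at least $\omega_-(r_2/2)$.
* If it meets $B(z,1/6)$ and leaves $B(z,0.19)$, its $D'$-length is at least $\omega_-(1/100)$.
* Otherwise it lies in $B(z,0.19)$, and its endpoints are within $\delta$ of $P_1$ and $P_2$. They are joined to these paths inside $B(z,1/4)$ with $D$-length at most $\omega_+(\delta)$ each. So its $D$-length is at least $\eta-2\omega_+(\delta)$.

In each case its $D'$-length is at least $\sigma$.

**The middle part is a shortcut.** Write $H'_s$ for the function $H_s$ of the field $h+f$. Since $f\le-\lambda$ on $B(z,1/8)$, the pattern gives $H_s'(w,z;B_6)\le a_1\eta e^{-\xi\lambda}$. By (5), (9) and the triangle inequality,
$$H'_s(y_1,y_2;B_6)\le a_1\eta e^{-\xi\lambda}+6a^+\omega_+(\delta)+o(1).$$
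The error is uniform because $\mathcal F$ is finite. By (8), the right side is at most $a_2\sigma$ once $s$ exceeds some $s_2(h)$. $\square$

### 5.3 Good discs

Let $\mathcal G=\sigma(h|_{\mathbb C\setminus B_1})$. Given $\mathcal G$, the field in $B_1$ is a zero-boundary free field plus the harmonic extension of its boundary values. Hence the conditional law of $h|_{B_{3/4}}$ is a.s. equivalent to its unconditional law. Write $(\cdot,\cdot)_\nabla$ for the Dirichlet inner product. Call $h$ *good* if the following hold.

* **(G1)** $D(\partial B_2,\partial B_3)\ge\kappa$, and some loop in $B_2\setminus\bar B_1$ surrounding $B_1$ has length at most $1/\kappa$.
* **(G2)** The conditional law of $h|_{B_{3/4}}$ gives mass at least $2p_1$ to every event of unconditional probability at least $p$.
* **(G3)** With conditional probability at least $1-p_1$ given $\mathcal G$, the field $h$ is tame and $\max_{f\in\mathcal F}|(h,f)_\nabla|\le C_2$.

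Goodness is $\mathcal G$-measurable. It is also determined by $h|_{B_7\setminus\bar B_{1/2}}$ modulo constants.

Given $\epsilon_0>0$, we can make $\mathbb P(h\text{ is good})\ge1-\epsilon_0$. First choose $\kappa$. Then choose $p_1$, using the equivalence of laws. Then choose $\omega_\pm$, take $\mathcal F$ from Lemma 11, and finally choose $C_2$. For (G3) use Markov's inequality.

For $z\in B_{3/4}$, let $v_k(z)$ be the disc of radius $100^{-k}$ centred at a nearest point of $\frac1{10}100^{-k}\mathbb Z^2$. The annuli $8v_k(z)\setminus\frac14\overline{v_k(z)}$ are disjoint for different $k$. As $z$ varies, there are at most $C^n$ sequences $(v_k(z))_{n<k\le2n}$. By Lemma 3 we can therefore fix $\epsilon_0$ so that, with probability tending to $1$ as $n\to\infty$,
$$\text{for all }z\in B_{3/4},\quad h^{v_k(z)}\text{ is good for at least half of the }k\in(n,2n].\tag{11}$$

### 5.4 Proof of Proposition 9

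Fix $x\in\bar B_{1/2}$, $V=B(x,1/8)$ and $y\in V\setminus\{x\}$. Let $\Gamma$ be the geodesic from $x$ to $y$, parametrised by length. Put $\Delta=D(x,y)$ and $\Delta'=D(x,\partial V)$. Let $a_3\in(a_2,a^+)$ be a constant to be chosen. In Steps 1–4, $o(1)$ denotes a quantity that vanishes when first $s\to\infty$ and then $n\to\infty$.

Let $\mathcal V_n$ be the set of discs $v=B(w,100^{-k})$ with $n<k\le2n$, $w\in\frac1{10}100^{-k}\mathbb Z^2\cap B_{3/4}$ and $x,y\notin8v$. For $v\in\mathcal V_n$ define:

* $X_v$, the supremum of the lengths of the shortcuts of $\Gamma$ at level $s$ in $v$, or $0$ if there are none;
* $Z_v$, the time that $\Gamma$ spends in $\bar v$ if $h^v$ is good, and $0$ otherwise.

Put $X=\frac1n\sum_vX_v$ and $Z=\frac1n\sum_vZ_v$. The set $\mathcal V_n$ splits into $C_3n$ classes, in each of which the discs $5v$ are disjoint. Hence $X,Z\le C_3\Delta$.

**Step 1: a weight that is stable under local changes.** Put $\delta=100^{-n}$. Let
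$$\hat H=\inf\sum_jH_s(x_j,x_{j+1};B(x_j,3\delta)),$$
where the infimum is over finite chains in $V$ from $x$ to $y$ with $|x_j-x_{j+1}|\le\delta$. Then $\hat H\ge H_s(x,y;B(x,1/6))$. Define
$$\psi=\min\{1,\ (\hat H-a_3\Delta)_+,\ (\Delta'-\Delta)_+\}.$$
If $\psi>0$, then $\Gamma\subset V$.

For $v$ with centre $w$, define $\psi_v$ by the same formula with two changes. Steps of a chain that start in $B(w,4\delta)$ cost nothing, and the parts of paths inside $B(w,4\delta)$ have zero length. Then $\psi_v$ is determined by the field outside $8v$.

These changes reduce $\Delta$ and $\Delta'$ by at most the $D$-diameter of $B(w,4\delta)$. They reduce $\hat H$ by at most nine times the maximal cost of one step. Indeed, everything from the first to the last free step can be replaced by nine steps along a line segment. By (F2) and (5), $\max_v|\psi-\psi_v|=o(1)$ a.s. Since $\mathbb E\Delta<\infty$,
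$$\mathbb E\big[\Delta\max_v|\psi-\psi_v|\big]=o(1).\tag{12}$$

**Step 2: good discs cover the geodesic.** Integrate (11) along $\Gamma$, discarding the time spent within $\delta$ of its endpoints. This gives
$$\mathbb E[\psi Z]\ge\tfrac12\mathbb E[\psi\Delta]-o(1).\tag{13}$$

**Step 3: good discs produce shortcuts.** Fix $v=B(w,r)\in\mathcal V_n$. Since $8v\subset B_1$, the field $h^v$ outside $B_1$ and the field $h$ outside $v$ generate the same $\sigma$-field $\mathcal G_v$. Both $\phi(v)$ and $\psi_v$ are $\mathcal G_v$-measurable.

Let $E_v\in\mathcal G_v$ be the event that $h^v$ is good and satisfies (7) for the rescaled endpoints. If $Z_v>0$, then $\Gamma$ enters $\bar v$, so $E_v$ holds by the first part of (G1). By the loop in (G1), a geodesic spends time at most $e^{\xi\phi(v)}/\kappa$ in $\bar v$. Thus
$$\kappa Z_v\le e^{\xi\phi(v)}\mathbf 1_{E_v}.$$

Let $R_v$ be the event that $h^v$ is tame, satisfies $\max_f|(h^v,f)_\nabla|\le C_2$, and has a pattern at level $s+\phi(v)-\lambda$. By Lemma 10, (G2) and (G3),
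$$\mathbb P(R_v\mid\mathcal G_v)\ge p_1\quad\text{on }E_v\cap\{s+\phi(v)-\lambda\ge s_1\}.$$
Put $f_v=f((\cdot-w)/r)$. By Lemma 11 and (F1),
$$\max_{f\in\mathcal F}X_v(h+f_v)\ge\sigma e^{\xi\phi(v)}\quad\text{on }E_v\cap R_v\cap\{s+\phi(v)\ge s_2(h^v)\}.$$
Adding $f_v$ changes neither $\psi_v$ nor $h_1(0)$. So the Cameron–Martin formula gives
$$\mathbb E[\psi_vX_v]=\mathbb E\Big[\psi_vX_v(h+f_v)\,e^{-(h^v,f)_\nabla-\frac12(f,f)_\nabla}\Big].$$
Average over $f\in\mathcal F$ and use the three preceding displays. We obtain $\mathbb E[\psi_vX_v]\ge c_1\mathbb E[\psi_vZ_v]$, up to an error that tends to $0$ as $s\to\infty$ for fixed $v$. The constant $c_1>0$ does not depend on $v,n,s,x,y$ or $a_3$. Summing over the finite set $\mathcal V_n$ and using (12) and (13),
$$\mathbb E[\psi X]\ge\tfrac12c_1\mathbb E[\psi\Delta]-o(1).\tag{14}$$

**Step 4: shortcuts lower $\hat H$.** Suppose $\psi>0$. One of the $C_3n$ classes supplies disjoint shortcuts of total length at least $X/(2C_3)$. Form a chain along $\Gamma$ in which each of these shortcuts is one step. Cut the rest of $\Gamma$ into pieces of diameter at most $\delta$. The number of pieces can be bounded independently of $s$, so (5) gives, almost surely,
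$$a_3\Delta<\hat H\le a^+\Delta-\frac{a^+-a_2}{2C_3}X+o(1).$$
Since $X\le C_3\Delta$, dominated convergence yields
$$\mathbb E[\psi X]\le2C_3\,\frac{a^+-a_3}{a^+-a_2}\,\mathbb E[\psi\Delta]+o(1).\tag{15}$$
Fix $a_3<a^+$ so that the coefficient in (15) is at most $c_1/4$. Then (14) and (15) give $\mathbb E[\psi\Delta]=o(1)$. Consequently, for every fixed pair $x,y$ as above,
$$\big(H_s(x,y;B(x,1/6))-a_3D(x,y)\big)_+\mathbf 1_{\{\Delta<\Delta'\}}\to0\quad\text{in probability as }s\to\infty.\tag{16}$$

**Step 5: the contradiction.** Fix $a_4\in(a_3,a^+)$ and $\epsilon>0$. Choose $r$ so small that, with probability at least $1-\epsilon$, we have $D(x,y)<D(x,\partial B(x,1/8))$ for all $x\in\bar B_{1/2}$ and $|x-y|\le2r$.

Apply (16) to a sufficiently fine finite net of pairs, and use (5) and (F2) to move to the net. Since $D$ is bounded below on pairs at Euclidean distance $r$, for large $s$ we get, with probability at least $1-2\epsilon$,
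$$H_s(z,w;B(z,1/4))<a_4D(z,w)\qquad\text{for all }z\in\bar B_{1/2},\ |w-z|=r.$$
This implies $\mathrm A^+(a_4)$ for $h+s$ at every $(z,1/4)$. Hence $q^+(a_4,s)\to0$, which contradicts $a_4<a^+$. $\square$

## 6. Proof of Theorem 1

We now work on a fixed typical LQG sphere. The constants $c,C$ may depend on it, and $\mathbf P_x$ is the law of LBM.

**Hitting times.** Let $\tau$ be the hitting time of $\bar B(y,\rho)$, and put $u(x)=\mathbf E_xe^{-L^d\tau}$. Then $u$ is positive and continuous, and it lies in $\mathcal S^+\cap\mathcal S^-$ for the measure $L^d\mu$ on the complementary disc.

Fix $a>a^+$, $0<a'<a^-$ and $\zeta>0$. We claim that, for large $L$, all $x,y$ and all $\rho\in[\exp(-L^{\zeta/8}),L^{-M}]$,
$$a'LD(x,y)-L^\zeta\le-\log\mathbf E_xe^{-L^d\tau}\le aLD(x,y)+L^\zeta.\tag{17}$$
Apply Proposition 8 with $\zeta/2$ and $o=y$. The left inequality follows from part (b) with $V=\mathbb S$, because $u\le1$ and $LD(\cdot,y)\le1$ on $\bar B(y,2\rho)$.

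For the right inequality, note that from $\bar B(y,2\rho)$ Brownian motion hits $\bar B(y,\rho)$ before leaving $B(y,4\rho)$ with probability at least $c$. As in Lemma 2, Jensen's inequality gives $u\ge c$ on $\bar B(y,2\rho)$. For other $x$, apply part (a) to a geodesic from $y$ to $x$, after its last visit to $\bar B(y,2\rho)$.

Letting $L\to\infty$ in (17) shows that $a^-\le a^+$. By Propositions 6 and 9,
$$\mathfrak a:=a^+=a^-\in(0,\infty).$$
We shall prove the theorem with
$$\mathfrak c=(d-1)(\mathfrak a/d)^{d/(d-1)}.$$

**Polynomial bounds.** For $t\le1$,
$$p_t(x,y)\le Ct^{-2},\qquad p_t(y,y)\ge\mu(\mathbb S)^{-1},\qquad|p_t(w,y)-p_t(y,y)|\le Ct^{-2}|w-y|^c.\tag{18}$$
We recall the spectral argument, as in [MRVZ]. Let $-\mathcal L$ be the generator. The inverse of $\mathcal L$ on mean-zero functions has kernel $G_x(y)$, the logarithmic kernel of the sphere centred with respect to $\mu$. Since $\mu(B(x,r))\le Cr^\alpha$, the map $x\mapsto G_x\in L^2(\mu)$ is bounded and Hölder continuous. Moreover
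$$p_t(x,y)=\mu(\mathbb S)^{-1}+\langle G_x,\mathcal L^2e^{-t\mathcal L}G_y\rangle,$$
first almost everywhere and then everywhere by continuity. Since $0\le\mathcal L^2e^{-t\mathcal L}\le t^{-2}$, we get (18).

We also need, for small $r$,
$$\sup\{p_t(w,w'):t\le1,\ |w-w'|\ge r\}\le Cr^{-C}.\tag{19}$$
By the semigroup property, symmetry and (18),
$$p_t(w,w')\le Ct^{-2}\sup_z\mathbf P_z\big(\text{LBM hits }\partial B(z,r/2)\text{ by time }t\big).$$
Choose $\chi$ with $D(x,y)\ge c|x-y|^\chi$, and put $L=t^{-1/d}$. If $L\le Cr^{-2\chi}$, then (18) gives (19). Otherwise, cover the circle by $CL^M$ discs of radius $L^{-M}$ centred on it. By (17) and Markov's inequality, each is hit by time $t$ with probability at most $\exp(1-cL^{1/2}+L^{1/4})$. This proves (19).

**Reduction to hitting times.** Take $\rho=t^{M_1}$, with $M_1\ge M$ large. For each fixed $b\in(0,1)$, all small $t$ and all $x,y$,
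$$c\,\mathbf P_x(\tau\le bt)\le p_t(x,y)\le t^{-C}\,\mathbf P_x(\tau\le t).\tag{20}$$
Indeed, (18) gives $p_{t'}(w,y)\ge c$ for $t'\in[(1-b)t,t]$ and $|w-y|\le\rho$. Likewise, (19) gives $p_{t'}(w,y')\le t^{-C}$ for $t'\le t$, $|w-y|=\rho$ and $|y'-y|\le\rho/2$. Apply the strong Markov property at $\tau$ and use continuity of the density. When $x\in\bar B(y,\rho)$, use (18) directly.

**Conclusion.** Fix $\varepsilon\in(0,1)$. It suffices to verify the bounds of Theorem 1 eventually along any sequence $(t,x,y)$ with $t\to0$ that stays in one of the following two cases.

*Case 1: $D(x,y)^d\ge t^{1-\varepsilon}$.* Put $n=\mathfrak c\,\Theta/(d-1)$, so that $n\ge ct^{-\varepsilon/(d-1)}$. For fixed $\theta>0$ take $L=(\theta n/t)^{1/d}$. Then $\mathfrak aLD(x,y)=d\theta^{1/d}n$, and $t^{-1/d}\le L\le t^{-1}$ for small $t$. By (17) with $\zeta<\varepsilon/(d-1)$,
$$\frac1n\log\mathbf E_xe^{-\theta n\tau/t}\to-d\theta^{1/d}\qquad\text{for every }\theta>0.\tag{21}$$

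We finish with the usual proof of de Bruijn's Tauberian theorem. Given $b>0$, take $\theta=b^{-d/(d-1)}$. Markov's inequality gives
$$\limsup\frac1n\log\mathbf P_x(\tau\le bt)\le\theta b-d\theta^{1/d}=-(d-1)b^{-1/(d-1)}.$$
Under the probability measure tilted by $e^{-\theta n\tau/t}$, we have $\tau/t\to\theta^{1/d-1}=b$ in probability. This follows from Markov's inequality and (21) at values slightly above and below $\theta$. Undoing the tilt, for each $\delta>0$,
$$\liminf\frac1n\log\mathbf P_x(|\tau/t-b|\le\delta)\ge\theta(b-\delta)-d\theta^{1/d}.$$
Varying $b$ and letting $\delta\to0$, we find that $\frac1n\log\mathbf P_x(\tau\le bt)\to-(d-1)b^{-1/(d-1)}$ for every $b>0$.

Insert this in (20) and let $b\uparrow1$. Since $\log(1/t)=o(n)$, we obtain $\log p_t(x,y)=-(\mathfrak c+o(1))\Theta$.

*Case 2: $D(x,y)^d<t^{1-\varepsilon}$.* Here $\Theta=o(t^{-\varepsilon})$, because $d>2$. So the upper bound follows from (18).

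For the lower bound, use (17) with $L^d=t^{-1-\varepsilon}$ and $\zeta=\varepsilon/2$. Then $LD(x,y)\le t^{-2\varepsilon/d}$ and $L^\zeta\le t^{-\varepsilon/2}$. Therefore
$$\mathbf P_x(\tau\le t/2)\ge\mathbf E_xe^{-L^d\tau}-e^{-t^{-\varepsilon}/2}\ge e^{-o(t^{-\varepsilon})}.$$
By (20), $p_t(x,y)\ge\exp(-t^{-\varepsilon})$ for small $t$.

This proves the two-sided bound. The uniform limit follows by multiplying its logarithm by $t^{1/(d-1)}$, letting $t\to0$, and then letting $\varepsilon\to0$. $\blacksquare$
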